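# A counterexample to the circuit diameter conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borgwardt, Finhold and Hemmecke conjectured that every $d$-dimensional polyhedron with $f$ facets has circuit diameter at most $f-d$. We show that this is false, even for bounded simple polytopes. For every $d\ge 39$ there is a simple rational $d$-polytope with $2d$ facets whose circuit diameter is at least $d+\lfloor d/39\rfloor$. The proof is self-contained and uses no computer calculation.

## 1. Introduction

Let $P=\{x\in\mathbb R^d: Hx\le b\}$ be a pointed, full-dimensional polyhedron, with one inequality for each of its $f$ facets. A nonzero vector $g$ is a *circuit* if $Hg$ has inclusion-minimal support among the vectors $Hx$ with $x\neq0$. Equivalently, the rows of $H$ that vanish on $g$ have rank $d-1$. We do not normalize circuits, so they form finitely many rays.

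A *circuit walk* is a sequence $x^0,\dots,x^k\in P$ in which every step $g^t=x^t-x^{t-1}$ is a circuit and is maximal, meaning that $x^t+\lambda g^t\notin P$ for all $\lambda>0$. Write $\operatorname{dist}(u,v)$ for the least length of a circuit walk from $u$ to $v$. The *circuit diameter* of $P$ is the maximum of $\operatorname{dist}(u,v)$ over all ordered pairs of vertices. Edge walks are circuit walks, so the circuit diameter is at most the graph diameter.

The Hirsch bound $f-d$ on the graph diameter fails for unbounded polyhedra (Klee and Walkup [9]) and for polytopes (Santos [12], see also [10]). A disproof of the polynomial Hirsch conjecture by OpenAI has also been reported recently, see [6]. Borgwardt, Finhold and Hemmecke proposed that the Hirsch bound becomes true once circuit steps are allowed.

**Circuit diameter conjecture** ([3], see also [4]). *Every $d$-dimensional polyhedron with $f$ facets has circuit diameter at most $f-d$.*

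This question motivates their study of dual network flow polyhedra [4]. Black, Borgwardt and Brugger [1] call it the main open problem of the area.

### Previous results

The bound $f-d$ holds if steps need not be maximal (Borgwardt, De Loera and Finhold [2]). For maximal steps, the best general upper bound is Natura's $O((f-d)^2\log(f-d))$ [11]. Earlier bounds depended on numerical parameters of the constraints [7, 8].

No polyhedron, bounded or unbounded, was known to have circuit diameter greater than $f-d$, and the natural candidates had failed:

- Stephen and Yusun [13] showed that the Klee–Walkup polyhedron satisfies the conjecture.
- Borgwardt, Stephen and Yusun [5] proved the conjecture for $(f,d)=(8,4)$. They also showed that wedges, the main tool for constructing non-Hirsch polytopes, can create shortcuts for circuit walks.
- Black, Borgwardt and Brugger [1] showed that the apices of the spindles in [10, 12], including the two explicit non-Hirsch polytopes of [10], are joined by circuit walks of length at most the dimension. They asked whether any $d$-dimensional spindle needs $d+1$ circuit steps.

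Here a *spindle* is a polytope with two vertices, its *apices*, such that every facet contains exactly one of them.

### New results

**Theorem 1.** *For every $d\ge39$ there is a simple rational $d$-dimensional spindle with $2d$ facets whose apices $u,v$ satisfy*
$$\operatorname{dist}(u,v)\ \ge\ d+\lfloor d/39\rfloor .$$
*In particular, there is a $39$-dimensional polytope with $78$ facets and circuit diameter at least $40$, and the circuit diameter conjecture is false.*

The theorem answers the spindle question of [1]. It also disproves the circuit $d$-step and non-revisiting conjectures of [5] and the monotone version of the circuit diameter conjecture (Section 5). Together with [2], it shows that maximality of the steps is by itself enough to break the Hirsch bound, even when a walk may use every circuit direction and cross the interior.

### Outline and sources of ideas

Section 2 proves a circuit analogue of Santos's strong $d$-step theorem [12]. We use his wedge-and-perturb operation. We do not track circuit distance under this operation. Instead we track the absence of a *flag walk*, in which the inequalities tight at the target become tight one at a time and stay tight. This property survives wedges over facets containing the starting vertex. For a generic right-hand side, a walk meeting the Hirsch bound must be a flag walk. Perturbing the right-hand side and describing the circuits of a wedge both appear in [5].

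Sections 3 and 4 construct an $8$-dimensional system with no flag walk. Its first three steps are forced to end near a vertex $w$ of triangle $\times$ segment $\times$ triangle. A projection to the plane sends these $18$ vertices in $18$ different directions, which lets us place a separate obstacle in front of each one. The obstacle for $w$ stops the walk at its sixth step. Using an angle in the plane to record a position in the other factors is inspired by the twisted products of Matschke, Santos and Weibel [10].

## 2. From flag walks to circuit distance

An *$(m,r)$-system* is a pair $(M,b)$, with $M\in\mathbb Q^{m\times r}$ of rank $r$ and $b\in\mathbb Q^m$, such that

- $P(M,b)=\{x\in\mathbb R^r: x\ge0,\ Mx\le b\}$ is bounded;
- $b>0$, and $Mv=b$ for some $v>0$.

Strict vector inequalities are coordinatewise. Redundant inequalities are allowed. The *circuits of $M$* are the circuits defined by the stacked matrix $[I;M]$.

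A vector $g$ *holds* row $j$ of $M$ if $M_jg=0$. If $g$ is a circuit with support $S$, then the rows it holds, restricted to the columns in $S$, have rank $|S|-1$. Hence
$$|S|\ \le\ 1+\#\{\text{rows of }M\text{ held by }g\text{ that are not identically zero on }S\}. \tag{1}$$

**Definition.** A *flag walk* is a sequence $0=x^0,x^1,\dots,x^m$ in $P(M,b)$, together with an ordering $j_1,\dots,j_m$ of the rows of $M$, such that for each $t\ge1$:

1. the step $x^t-x^{t-1}$ is zero or a circuit of $M$;
2. the rows $j_1,\dots,j_t$ are tight at $x^t$.

Zero steps are allowed so that limits of flag walks are flag walks.

**Theorem 2.** *Suppose that some $(m,r)$-system has no flag walk. Then there is a simple rational $m$-dimensional spindle with $2m$ facets whose apices satisfy $\operatorname{dist}(u,v)\ge m+1$ and $\operatorname{dist}(v,u)\ge m$.*

We first show how to add columns.

**Lemma 3.** *If $r<m$ and some $(m,r)$-system has no flag walk, then some $(m,r+1)$-system has no flag walk.*

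*Proof.* Let $(M,b)$ be the given system, with $Mv=b$. Since $r<m$, there is a row $j$ whose deletion leaves a matrix of rank $r$. Then $e_j$ is not in the column space of $M$.

Define $\pi:\mathbb R^{r+1}\to\mathbb R^r$ by $\pi(x)=(x_1+x_{r+1},x_2,\dots,x_r)$. For rational $\varepsilon\in[0,1]$ define
$$M^\varepsilon x=M\pi(x)+\varepsilon x_{r+1}e_j,\qquad b^\varepsilon=b+\tfrac12\varepsilon v_1e_j .$$
For $\varepsilon>0$ the matrix $M^\varepsilon$ has rank $r+1$. It maps the positive vector $(v_1/2,v_2,\dots,v_r,v_1/2)$ to $b^\varepsilon>0$.

If $x\in P(M^\varepsilon,b^\varepsilon)$, then $x\ge0$ and $\pi(x)\in P(M,b^1)$. The latter polyhedron is bounded, since it has the same recession cone as $P(M,b)$. So the sets $P(M^\varepsilon,b^\varepsilon)$ are uniformly bounded, and $(M^\varepsilon,b^\varepsilon)$ is an $(m,r+1)$-system for every $\varepsilon>0$.

*Claim.* Let $\varepsilon_n\downarrow0$, let $g^{(n)}$ be a circuit of $M^{\varepsilon_n}$, and suppose $g^{(n)}\to g$. Then $\pi(g)$ is zero or a circuit of $M$.

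Pass to a subsequence on which a fixed set of $r$ row indices of $[I;M^{\varepsilon_n}]$ gives independent rows vanishing on $g^{(n)}$. We show that $r$ independent rows of $[I;M^0]$ vanish on $g$. This is clear if row $j$ of $M^{\varepsilon_n}$ is not in the set. Otherwise the other $r-1$ rows cut out a two-dimensional subspace $E$ that does not depend on $n$. There are two cases.

- If row $j$ of $M^0$ is not identically zero on $E$, it serves as the $r$-th row.
- If it is identically zero on $E$, then row $j$ of $M^{\varepsilon_n}$ equals $\varepsilon_nx_{r+1}$ on $E$. So the coordinate $x_{r+1}$ is not identically zero on $E$, and it vanishes on every $g^{(n)}$ and hence on $g$. This coordinate serves as the $r$-th row.

Thus $g$ is zero or a circuit of $M^0$. Suppose it is a circuit. Columns $1$ and $r+1$ of $M^0$ are equal. If $g_1$ and $g_{r+1}$ are both nonzero, comparing supports with $e_1-e_{r+1}$ shows that $M^0g=0$, so $\pi(g)=0$. Otherwise we may assume $g_{r+1}=0$ by symmetry. Then $\pi(g)$ is a circuit of $M$, because a vector with smaller support for $[I;M]$ would extend by a zero to one for $[I;M^0]$. This proves the claim.

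Now suppose that $(M^{\varepsilon},b^{\varepsilon})$ has a flag walk for arbitrarily small $\varepsilon>0$. Pass to a subsequence on which the ordering of the rows is constant and all points of the walk converge. By the claim, the images of the limit points under $\pi$ form a flag walk of $(M,b)$, a contradiction. ∎

*Proof of Theorem 2.* By Lemma 3 we may assume $r=m$, so $M$ is invertible.

Every rational right-hand side sufficiently close to $b$ again gives an $(m,m)$-system with no flag walk. Indeed, the circuits do not depend on the right-hand side and lie on finitely many rays, so a convergent subsequence of flag walks would give a flag walk for $b$. We may therefore move $b$ off any finite collection of proper linear subspaces that depends only on $M$. We call this *genericity*, and name the subspaces as they arise.

Let $P=P(M,b)$, $u=0$ and $v=M^{-1}b$. At $u$ exactly the $m$ inequalities $x\ge0$ are tight, and at $v$ exactly the $m$ inequalities $Mx\le b$ are tight. Each group is linearly independent. So $P$ has dimension $m$, the $2m$ inequalities define distinct facets, and $P$ is a spindle. In particular, the circuits of $P$ are the circuits of $M$.

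Suppose $m+1$ inequalities are tight at some point, and let $J$ index the rows of $M$ among them. Then $b_J$ lies in the span of $|J|-1$ columns of $M_J$. Genericity excludes this, so $P$ is simple. By genericity, $v$ also lies in no subspace spanned by $m-1$ circuits. Hence $\operatorname{dist}(v,u)\ge m$.

Suppose that $0=x^0,\dots,x^k=v$ is a circuit walk with $k\le m$. Fix one generator of each ray of circuits, and write $x^t-x^{t-1}=\lambda_tz^t$, where $z^t$ is such a generator. By maximality, each step has a *blocking inequality*: one that is tight at $x^t$ and whose normal is not orthogonal to $z^t$. Choose one for each step. Call the list of generators and blocking inequalities the *type* of the walk. There are finitely many types.

For a fixed type, the blocking inequalities determine $\lambda_1,\dots,\lambda_k$ successively. These numbers are linear functions of the entries $b_j$ belonging to blocking rows of $M$. If fewer than $m$ distinct rows of $M$ are blocking, then $b=Mx^k$ lies in a subspace of dimension less than $m$ determined by the type. Genericity excludes this. Therefore $k=m$, and after renumbering the rows, step $t$ is blocked by row $t$ of $M$.

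Write the matrix $(M_tz^s)_{t,s}$ as $L+U$, with $L$ lower triangular and $U$ strictly upper triangular. The diagonal entries of $L$ are nonzero. Row $t$ is tight at $x^t$, so $L\lambda=b$. The walk ends at $v$, so $(L+U)\lambda=b$. Consequently
$$UL^{-1}b=0 .$$
Since $L$ and $U$ depend only on the type, genericity forces $U=0$. Thus all steps after step $t$ hold row $t$, and the walk is a flag walk. This contradiction gives $\operatorname{dist}(u,v)\ge m+1$. ∎

## 3. A system with 39 rows and 8 columns

### 3.1 A projection to the plane

Split the coordinates of $\mathbb R^8$ into three *blocks*
$$A=\{1,2,3\},\qquad B=\{4,5\},\qquad C=\{6,7,8\},$$
and put
$$v=(\tfrac13,\tfrac13,\tfrac13,\ \tfrac12,\tfrac12,\ \tfrac13,\tfrac13,\tfrac13).$$
A *corner* is a vector $w=e_\alpha+e_\beta+e_\gamma$ with $\alpha\in A$, $\beta\in B$, $\gamma\in C$. There are $18$ corners.

For a large integer $N$, define $y:\mathbb R^8\to\mathbb R^2$ by $y(x)=\sum_i x_ip_i$, where
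$$
\begin{aligned}
&p_1=N^2(1,0), && p_2=N^2(0,1), && p_3=N^2(-1,-1),\\
&p_4=N(1,3), && p_5=N(-1,-3),\\
&p_6=(1,4), && p_7=(2,1), && p_8=(-3,-5).
\end{aligned}
$$
Then $y(v)=0$. We write $y_w=y(w)$.

A vector $g\in\mathbb R^8$ is *balanced* if its entries sum to zero on each block. For a block $K$, put
$$\deg_K g=\max\{0,\ |K\cap\operatorname{supp}g|-1\},\qquad \deg g=\deg_Ag+\deg_Bg+\deg_Cg .$$
A balanced $g$ is a linear combination of $\deg g$ distinct vectors $e_i-e_k$, with $i<k$ in a common block. Exactly $\deg_Kg$ of them belong to block $K$.

**Lemma 4.** *For sufficiently large $N$, the $18$ vectors $y_w$ point in distinct directions and positively span $\mathbb R^2$. Moreover, the following hold for every corner $w$ and every balanced $g\in[-1,1]^8$.*

(a) *If $\deg g\le1$ and $y(g)\in\mathbb Ry_w$, then $g=0$.*

(b) *If $\deg g\le2$ and $y(g)=0$, then $g=0$.*

(c) *If $\deg g\le2$ and $y(g)=\theta y_w$ with $|\theta|\ge\frac12$, then $g$ vanishes on $B\cup C$.*

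(d) *If $\deg g\le3$ and $y(g)=0$, then $|g_\beta+g_\gamma|\le\frac{13}{12}$ for all $\beta\in B$ and $\gamma\in C$.*

*Proof.* Call $p_i-p_k$ an *edge* of a block if $i<k$ both lie in that block. The following ten slopes are distinct.

| Vectors | Slopes |
|---|---|
| $p_1,p_2,p_3$ | $0,\ \infty,\ 1$ |
| edges of $A$ | $-1,\ 1/2,\ 2$ |
| edge of $B$ | $3$ |
| edges of $C$ | $-3,\ 9/4,\ 6/5$ |

For $w=e_\alpha+e_\beta+e_\gamma$ we have $y_w=p_\alpha+O(N)$, so the direction of $y_w$ tends to that of $p_\alpha$. For large $N$, the $y_w$ therefore positively span the plane, none is parallel to an edge, and corners with different $\alpha$ give different directions.

If $w\ne w'$ have the same $\alpha$, then $y_w-y_{w'}$ is nonzero and its slope tends to that of an edge of $B$ or $C$. So $y_w$ and $y_{w'}$ are not parallel.

Statement (a) holds because no edge is parallel to $y_w$. Statement (b) holds because no two edges are parallel.

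For (c) and (d), note that if $\deg_Ag\le1$, then there is a unit vector $n$ orthogonal to an edge of $A$ such that
$$n\cdot y(g)=g_4\,n\cdot(p_4-p_5)+O(1). \tag{2}$$
By the table, $|n\cdot(p_4-p_5)|=\Theta(N)$ and $|n\cdot y_w|=\Theta(N^2)$.

In (c), the left side of (2) would have magnitude $\Omega(N^2)$ and the right side $O(N)$. So $\deg_Ag=2$ and $\deg_Bg=\deg_Cg=0$. Since $g$ is balanced, it vanishes on $B\cup C$.

In (d), the bound is immediate if $g$ vanishes on $B$ or on $C$. Otherwise $\deg_Bg$ and $\deg_Cg$ are both positive, so $\deg_Ag\le1$. Then (2) gives $|g_4|=|g_5|=O(1/N)$, which is at most $\frac1{12}$ for large $N$. ∎

Fix such an $N$.

### 3.2 The inequalities

Choose a rational convex $18$-gon $\Pi$ that contains $0$ in its interior and whose sides have the outer normals $y_w$. To obtain one, take the polygon with these normals circumscribed about the unit circle, and perturb the right-hand sides to be rational.

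Let $c_w$ be the midpoint of the side with normal $y_w$. After a small rational translation of $\Pi$, we may assume that $0$ lies on no line through two of the $36$ vertices and midpoints. Fix $\Pi$.

For each corner $w=e_\alpha+e_\beta+e_\gamma$ define
$$\rho_w(x)=\frac{y_w\cdot y(x)}{|y_w|^2},\qquad \ell_w(x)=x_\beta+x_\gamma-\frac56 .$$
Let $\eta\in(0,1)$ be rational. Define $36$ affine functions, all vanishing at $v$:
$$
\begin{aligned}
\varphi_q(x)&=q\cdot y(x) &&\text{for each vertex } q\text{ of }\Pi,\\
\varphi_w(x)&=c_w\cdot y(x)+\eta\,\rho_w(x)-\eta^3\ell_w(x) &&\text{for each corner } w.
\end{aligned}
$$
Put $\tau(x)=3-\sum_{i=1}^8x_i$. The system $\mathcal S_\eta$ consists of $x\ge0$ and the following $39$ rows:
$$
\begin{aligned}
\textstyle\sum_{i\in K}x_i&\le1 &&\text{for }K=A,B,C &&\text{(3 block rows)},\\
\eta^2\varphi_j(x)&\le\tau(x) &&\text{for each of the 36 functions }\varphi_j &&\text{(36 cut rows)}.
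\end{aligned}
$$

This is a $(39,8)$-system. Its feasible set lies in $[0,1]^8$, and all $39$ rows are strict at $0$ and tight at $v>0$. To check the rank, suppose that $g$ holds every row. The block rows show that $g$ is balanced. The rows $q$ then give $y(g)=0$, and the rows $w$ give $g_\beta+g_\gamma=0$ for all $\beta\in B$, $\gamma\in C$. So $g$ is constant on $B$ and on $C$, and being balanced it vanishes there. Lemma 4(b) now gives $g=0$.

## 4. The system has no flag walk

**Theorem 5.** *For all sufficiently small rational $\eta>0$, the system $\mathcal S_\eta$ has no flag walk.*

Suppose instead that there are flag walks $x^0,x^1,\dots$ for a sequence of values $\eta\to0$. Pass to a subsequence on which

- the ordering $j_1,j_2,\dots$ is constant;
- for each $t$, the set of rows held by step $t$ is constant;
- each $x^t$ converges to a point $X^t$.

All estimates below are for small $\eta$ in this subsequence. Implied constants depend only on $N$ and $\Pi$. For an affine function $F$, we write $\Delta F$ for its change during the step under discussion.

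### 4.1 The first three steps reach a corner

**Lemma 6.** *The rows $j_1,j_2$ are block rows, and $x^3=w+O(\eta^2)$ for a corner $w$.*

*Proof.* If a cut row is tight at a feasible point, then $\tau=O(\eta^2)$ there. If a step holds a cut row, then $\Delta\tau=O(\eta^2)$.

Let $t\le3$. Suppose inductively that $x^{t-1}$ is a sum of $t-1$ coordinate unit vectors from different blocks, and that $j_1,\dots,j_{t-1}$ are the rows of those blocks. Then $\tau(x^{t-1})=4-t$.

At $x^t$, either $t$ block rows are tight or some cut row is tight. In both cases $\tau(x^t)\le3-t+O(\eta^2)$. Thus $\Delta\tau\le-1+O(\eta^2)$, and step $t$ holds no cut row.

Let $S$ be the support of this step, and let $k$ be the number of held block rows whose block meets $S$. Each such block contains at least two elements of $S$. Since $\Delta\tau\neq0$, some element of $S$ lies outside these blocks. Together with (1), this gives $2k+1\le|S|\le k+1$. Hence $|S|=1$.

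So the step is $\lambda e_i$ with $\lambda\ge1-O(\eta^2)$. By feasibility, $i$ lies in a new block and $\lambda\le1$. If $t\le2$, then $\tau(x^t)\ge1$, so no cut row is tight. In that case $j_t$ must be the row of the new block and $\lambda=1$, which continues the induction. The case $t=3$ gives the assertion. ∎

### 4.2 Coordinates adapted to the corner

Fix the corner $w=X^3=e_\alpha+e_\beta+e_\gamma$. From now on the block rows $j_1,j_2$ stay tight, so the third block row reads $0\le\tau(x)$. Give this row the index $0$ and set $\varphi_0=0$. Each of the $37$ rows other than $j_1,j_2$ then has slack $\tau-\eta^2\varphi_j$.

Let $q^+,q^-$ be the endpoints of the side of $\Pi$ with midpoint $c_w$. Call the rows $q^+$ and $q^-$ *near*. Call the $34$ rows other than $j_1,j_2,w,q^+,q^-$ *far*. In particular, row $0$ is far.

Write $\rho=\rho_w$ and $\ell=\ell_w$, and set $\sigma(x)=(q^+-c_w)\cdot y(x)$. Since $q^+-c_w$ is orthogonal to $y_w$,
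$$y(x)=\rho(x)\,y_w+\sigma(x)\,n,\qquad\text{where } n=\frac{q^+-c_w}{|q^+-c_w|^2}.$$

For each near or far row $j$, let $D_j=\varphi_w-\varphi_j$. For the near rows $q^\pm$ this gives
$$D_\pm=\eta\rho\mp\sigma-\eta^3\ell,\qquad D_++D_-=2\eta\rho-2\eta^3\ell. \tag{3}$$

Each far row $j$ has an associated point $a_j\in\Pi$. It is the origin for row $0$, the vertex $q$ for row $q$, and the midpoint $c_{w'}$ for row $w'$. Then
$$D_j=\mu_j\rho+\nu_j\sigma+\eta^3F_j, \tag{4}$$
where $F_j$ is an affine function independent of $\eta$, and
$$\mu_j=(c_w-a_j)\cdot y_w+O(\eta),\qquad \nu_j=(c_w-a_j)\cdot n+O(\eta).$$
No $a_j$ lies on the side $[q^-,q^+]$. Hence there is a constant $\kappa>0$ with $\mu_j\ge\kappa$ for all far $j$.

The vectors $c_w-a_j$, for far $j$, are pairwise nonparallel. Indeed, a line through $c_w$ that does not contain its side meets the boundary of $\Pi$ in only one other point, and the origin lies on no line through $c_w$ and another vertex or midpoint.

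By Lemma 6, $\rho(x^3)=1+O(\eta^2)$ and $\sigma(x^3)=O(\eta^2)$. Therefore
$$D_\pm(x^3)=\eta+O(\eta^2),\qquad D_j(x^3)\ge\kappa/2\quad\text{for far }j. \tag{5}$$
The slack of row $j$ equals the slack of row $w$ plus $\eta^2D_j$. So no near or far row is tight at $x^3$, and hence $j_3=w$.

Consequently, for all $t\ge3$ we have $\tau(x^t)=O(\eta^2)$ and $D_j(x^t)\ge0$, with equality exactly when row $j$ is tight. For $t\ge4$, step $t$ holds row $j$ exactly when $\Delta D_j=0$. Let $h_t$ be the number of near or far rows held by step $t$.

**Lemma 7.** *Let $t\ge4$.*

(i) *The vector $G^t=X^t-X^{t-1}$ is balanced, lies in $[-1,1]^8$, and satisfies $y(G^t)=\rho(G^t)\,y_w$.*

(ii) $\deg G^t\le h_t+1$.

(iii) *If a far row is tight at $x^t$ along the subsequence, then $\rho(X^t)=0$ and $\ell(X^t)\le0$.*

(iv) *If $h_t\ge2$, then step $t$ changes every $D_j$ by $O(\eta^2)$. If, in addition, it holds a far row, then $\Delta\rho=O(\eta^3)$.*

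*Proof.* (i) Let $s\ge3$. All block sums of $X^s$ equal $1$, because $\tau(x^s)\to0$. The inequalities $D_\pm\ge0$ give
$$|\sigma|\le\eta\rho-\eta^3\ell\qquad\text{at }x^s. \tag{6}$$
Hence $\sigma(X^s)=0$, and (i) follows.

(ii) Consider step $t$ for a fixed $\eta$, and suppose it is nonzero. Let its support $S$ meet $k$ blocks. The step holds $j_1$, $j_2$, $w$ and $h_t$ further rows. At most $k+h_t$ of these are not identically zero on $S$:

- If $S$ meets the block of row $0$, at most $k-1$ of the rows $j_1,j_2$ count.
- Otherwise at most $k$ of them count, and row $0$ is one of the $h_t$ further held rows but does not count.

By (1), the step has degree $|S|-k\le h_t+1$. This bound also holds for a zero step. For small $\eta$ the support of the step contains that of $G^t$, so the bound passes to $G^t$.

(iii) If $D_j(x^t)=0$ for a far row $j$, then (4) and (6) give
$$\kappa|\rho|\le O(|\sigma|)+O(\eta^3)\le O(\eta)\,|\rho|+O(\eta^3)\qquad\text{at }x^t.$$
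So $\rho(x^t)=O(\eta^3)$. By (6), $\ell(x^t)\le\rho(x^t)/\eta^2=O(\eta)$.

(iv) Each held near or far row gives a linear equation for $(\Delta\rho,\Delta\sigma)$ with right-hand side $O(\eta^3)$. Its coefficient vector is $(\mu_j,\nu_j)$ for a far row and $(\eta,\mp1)$ for a near row.

If two held rows include a far one, their determinant is bounded away from zero. For two far rows this follows from the nonparallelism noted above, and for a far row and a near row it follows from $\mu_j\ge\kappa$. In these cases $\Delta\rho$ and $\Delta\sigma$ are $O(\eta^3)$.

If both near rows are held, then (3) gives
$$\Delta\sigma=0,\qquad\Delta\rho=\eta^2\Delta\ell. \tag{7}$$
In every case, (3) and (4) show that all $D_j$ change by $O(\eta^2)$. ∎

### 4.3 Steps four, five and six

We start from $\rho(X^3)=1$ and $\ell(X^3)=\frac76$.

**Step four.** *We have $\rho(X^4)\ge\frac12$ and $\ell(X^4)=\frac76$.*

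By (5), every $D_j(x^3)$ is at least $\eta/2$. Step four brings one of them to zero, so $h_4\le1$ by Lemma 7(iv). There are three cases.

- *No near or far row is held.* Then $\deg G^4\le1$ and $y(G^4)\in\mathbb Ry_w$. Lemma 4(a) gives $G^4=0$.
- *One far row is held.* Taking limits in $\Delta D_j=0$, and using (4) and $\sigma(G^4)=0$, gives $\rho(G^4)=0$. So $y(G^4)=0$ and $\deg G^4\le2$. Lemma 4(b) gives $G^4=0$.
- *One near row is held, say $q^+$.* Then $D_+(x^4)=\eta+O(\eta^2)$. Since $D_-(x^4)\ge0$, equation (3) gives $\rho(X^4)\ge\frac12$. By Lemma 7(iii), $j_4$ is not far. It is not $q^+$ either, so $D_-(x^4)=0$, and (3) gives $\rho(X^4)=\frac12$. Thus $y(G^4)=-\frac12y_w$ and $\deg G^4\le2$. By Lemma 4(c), $G^4$ vanishes on $B\cup C$.

The assertion holds in all three cases. By Lemma 7(iii), $j_4$ is a near row.

**Step five.** *We have $\ell(X^5)=\frac76$, and $j_5$ is the other near row.*

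Since $\rho(X^4)\ge\frac12$ and $\sigma(X^4)=0$, every far row has $D_j(x^4)\ge\kappa/4$. By (3), the near row other than $j_4$ has $D_j(x^4)\ge\eta/2$. Step five brings one of these values to zero, so $h_5\le1$ by Lemma 7(iv). Hence $\deg G^5\le2$.

If $j_5$ is far, then $\rho(X^5)=0$ by Lemma 7(iii). If $j_5$ is near, then $D_+(x^5)=D_-(x^5)=0$, and (3) again gives $\rho(X^5)=0$. In either case $y(G^5)=\theta y_w$ with $\theta\le-\frac12$.

By Lemma 4(c), $G^5$ vanishes on $B\cup C$, so $\ell(X^5)=\frac76$. Lemma 7(iii) now shows that $j_5$ is near.

**Step six is impossible.**

Both near rows have been used, so $j_6$ is far. By Lemma 7(iii), $\ell(X^6)\le0$. Therefore
$$G^6_\beta+G^6_\gamma=\ell(X^6)-\ell(X^5)\le-\tfrac76 . \tag{8}$$
Step six holds both near rows, so (7) applies. In particular, $y(G^6)=0$.

If the step also holds a far row, then $\Delta\rho=O(\eta^3)$ by Lemma 7(iv). By (7), $\Delta\ell=O(\eta)$, which contradicts (8).

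Otherwise $h_6=2$, so $\deg G^6\le3$. Lemma 4(d) gives $|G^6_\beta+G^6_\gamma|\le\frac{13}{12}<\frac76$, which again contradicts (8).

This proves Theorem 5. ∎

## 5. Proof of the main theorem and consequences

*Proof of Theorem 1.* By Theorems 5 and 2, there is a simple rational $39$-dimensional spindle $P$ with $78$ facets whose apices satisfy $\operatorname{dist}(u,v)\ge40$ and $\operatorname{dist}(v,u)\ge39$.

Circuit distances add under Cartesian products, as in the glueing construction of [4]. By support-minimality, the circuits of $P_1\times P_2$ are the vectors $(g,0)$ and $(0,g)$, where $g$ is a circuit of the relevant factor. Such a step is maximal in the product exactly when it is maximal in that factor. So circuit walks in the product are exactly the interleavings of circuit walks in the factors.

Write $d=39k+s$ with $0\le s<39$. The product $P^k\times[0,1]^s$ is a simple rational $d$-dimensional spindle with $2d$ facets. The distance from its apex $(u,\dots,u,0,\dots,0)$ to its apex $(v,\dots,v,1,\dots,1)$ is at least $40k+s=d+\lfloor d/39\rfloor$. ∎

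Several variants of the conjecture fail as well.

1. **The $d$-step and non-revisiting conjectures.** The circuit $d$-step conjecture is the case $f=2d$, which Theorem 1 refutes directly. Borgwardt, Stephen and Yusun [5] proved that their circuit non-revisiting conjecture implies the circuit diameter conjecture, so it is false too.

2. **The monotone conjecture.** This asks for a strictly improving circuit walk of length at most $f-d$ from any vertex to an optimal vertex of any linear objective [1]. It fails in $P$ for the starting vertex $u$ and every objective whose unique optimum is $v$.

3. **Walking in either direction.** Circuit distance is not symmetric, but choosing the better direction does not restore the bound. In $P\times P$, the distance between the vertices $(u,v)$ and $(v,u)$ is at least $79$ in both directions, while $f-d=78$.

Theorem 1 and Natura's bound [11] place the largest circuit diameter of a polytope with $f-d=m\ge39$ between $m+\lfloor m/39\rfloor$ and $O(m^2\log m)$. Whether it is $O(m)$ remains open.
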